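\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{de}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{ex}[thm]{Example}
\def\pf{\noindent{\bf Proof.\ \,}}
\def\eop{\hfill$\square$\medskip}
\def\ZZ{{\mathbb Z}}
\def\MM{{\mathbb M}}
\def\vac{{\bf 1}}
\def\a{\alpha}
\def\l{\lambda}
\def\s{\sigma}
\def\w{\omega}
\def\h{{\mathfrak h}}
\def\F{{\mathcal F}}
\def\M{{\mathcal M}}
\def\G{{\mathcal G}}
\def\tr{{\rm tr}}
\def\wt{{\rm wt}}
\def\ord{{\rm ord}}
\def\Aut{{\rm Aut}}

\begin{document}

\begin{center}
{\Large\bf Generators and automorphism groups for the vertex algebras of modular moonshine}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
To an element $g$ of prime order $p$ in the Monster, Borcherds and Ryba attached a vertex algebra ${}^gV$ in characteristic $p$. Griess and Lam identified it for the class $3C$, where the automorphism group is a Chevalley group of type $E_8$. We determine the automorphism group for every element of prime order. It is a Chevalley group for the classes $2B$, $3B$, $3C$, $5B$, $7B$, $13B$, and an explicit finite group for all the others.

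In the finite cases, ${}^gV$ is generated in weight 2 unless $p=47$. For $p=59$ and $71$ it is the simple Virasoro vertex algebra of central charge 24. For $2B$ it comes from the lattice $D_{12}^+$, and for $3B$, $5B$, $7B$, $13B$ from symplectic fermions.
\end{abstract}

\tableofcontents

\begin{center}
{\bf\Large Table of Notations}\\[2mm]
\small
\begin{tabular}{|c|c|c|}
\hline
\bf Notation&\bf Explanation&\bf In text\\ \hline\hline
$a(n)$&the mode of $a$ which lowers weights by $n$&(\ref{basic})\\ \hline
$A(\rho)$, $\G$&coordinate changes&(\ref{coord})\\ \hline
$\F$, $\F_{tw}$&symplectic fermion Fock spaces&(\ref{fermions})\\ \hline
$k$, $R$&$\overline{\mathbb F}_p$ and its ring of Witt vectors&(\ref{basic})\\ \hline
$\s$, $\ell$&an element of class $\ell B$, where $\ell\in\{2,3\}$&(\ref{form})\\ \hline
$T_g$&McKay--Thompson series&(\ref{cohom})\\ \hline
$U={}^gV$&$\hat H^0(g,V)\oplus\hat H^1(g,V)$&(\ref{basic})\\ \hline
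VA&vertex algebra or superalgebra&\\ \hline
$V_L$&standard form of a lattice VA, over $R$ or $k$&(\ref{form})\\ \hline
$Vir(c)$&simple Virasoro VA over $k$, central charge $c$&(\ref{structure})\\ \hline
$X^{[p]}$&$X$ with $z$ replaced by $z^p$&(\ref{twist})\\ \hline
\end{tabular}
\end{center}

\section{Introduction}

Ryba's modular moonshine \cite{R} attaches a vertex algebra ${}^gV$ in characteristic $p$ to an element $g$ of prime order $p$ in the Monster $\MM$. Borcherds and Ryba \cite{BR} defined it as the Tate cohomology of a form of the Moonshine VOA. Its Brauer characters are known from \cite{BR,B98,B99,C}.

Much less is known about the algebra itself. Griess and Lam \cite{GL} proved that for the class $3C$ it is the $E_8$ lattice VA with rescaled weights, so its automorphism group is much larger than the Thompson group. As far as we know, this is the only class for which the automorphism group has been found. The later articles \cite{U,CU} study module structures, and \cite{CK,GL2} study lattice VAs in positive characteristic. Here we treat every class of prime order.

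\begin{de}\label{twist}
We extend scalars to $k=\overline{\mathbb F}_p$. An automorphism of ${}^gV$ is required to preserve weights, parity and the Virasoro element $\w$. For a VA $X$ over $k$, let $X^{[p]}$ be the same space with vertex operators $Y(a,z^p)$ and weights multiplied by $p$.

We say that $g$ has type $p+$ if it is not in $2B$, $3B$, $3C$, $5B$, $7B$ or $13B$. Each of the 15 primes dividing $|\MM|$ has one class of subgroups $\langle g\rangle$ of type $p+$.
\end{de}

\begin{thm}\label{main}
Let $g\in\MM$ have prime order $p$. If $g$ is not of type $p+$, then $\Aut({}^gV)$ is the following Chevalley group over $k$.
\[
\begin{array}{|c|c|c|c|c|c|}\hline
2B&3B&3C&5B&7B&13B\\ \hline
HSpin_{24}&Sp_{12}&E_8&Sp_6&Sp_4&Sp_2\\ \hline
\end{array}
\]
If $g$ has type $p+$, then $\Aut({}^gV)$ is the following finite group.
\[
\begin{array}{|c|c|c|c|c|c|c|c|}\hline
p&2&3&5&7&11&13&17\\ \hline
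\dim{}^gV_2&4372&783&134&51&17&12&7\\ \hline
\Aut&\mathbb B&Fi_{24}&HN.2&He.2&M_{12}.2&L_3(3).2&PGL_2(7)\\ \hline
\end{array}
\]
\[
\begin{array}{|c|c|c|c|c|c|c|c|c|}\hline
p&19&23&29&31&41&47&59&71\\ \hline
\dim{}^gV_2&6&4&3&3&2&1&1&1\\ \hline
\Aut&S_5&S_4&S_3&S_3&2&2&1&1\\ \hline
\end{array}
\]
\end{thm}

\begin{thm}\label{structure}
(i) If $g$ has type $p+$ and $p\ne47$, then ${}^gV$ is generated by ${}^gV_2$. If $p=47$, it is generated by $\w$ and one vector of weight 3, and not by $\w$ alone.

(ii) ${}^gV\cong Vir(24)$ for $p=59,71$, and ${}^gV\cong Vir(12)\otimes Vir(12)$ for $p=41$.

(iii) For $g\in2B$, ${}^gV\cong(V_{D_{12}^+})^{[2]}$.

(iv) For $g\in3B,5B,7B,13B$, ${}^gV\cong\F^+\oplus\F_{tw}^-$, built from $24/(p-1)$ symplectic fermions (\ref{fermions}).
\end{thm}

\begin{ex}\rm
In characteristic 71, the simple Virasoro VA of central charge 24 has character $T_{71A}=q^{-1}+q+q^2+q^3+q^4+2q^5+\cdots$, a Hauptmodul. It has only one vector of weight 4, up to scalars, because $5c+22=142$ vanishes in $k$.
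\end{ex}

The main new tool is in Section \ref{large}. A new generator of ${}^gV$ would give a torus two-point function which, at a 2-torsion point, is a modular form vanishing to high order modulo $p$. This is impossible for $p\ge7$, except in weight 3 when $p=47$. Small primes are treated with the Leech lattice, starting from the covering procedure of \cite{GL}.

The classification of finite simple groups is used only in (\ref{smallaut}). The entry for $3C$ is due to \cite{GL}. We determine groups of $k$-points and make no claim about group schemes. The results we quote are stated in Appendix A.

\section{Tate cohomology VAs}

\begin{nota}\label{basic}\rm
Let $R$ be the ring of Witt vectors of $k$, with a fixed embedding in $\mathbb C$. Let $V$ be Carnahan's self-dual form of the Moonshine VOA, taken over $R$ (\ref{form}). Put $U={}^gV=\hat H^0(g,V)\oplus\hat H^1(g,V)$.

Cup products make $U$ a VA over $k$ with $U_0=k\vac$ and $U_1=0$. By Tate duality it has a nondegenerate invariant bilinear form. The divided powers $L_{\pm1}^{(j)}$ act on $V$ and $U$. For homogeneous $a$ we write $a(n)=a_{n+\wt\,a-1}$, and we extend this linearly.
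\end{nota}

We often use the following consequence of locality and associativity, valid over any ring \cite[Section 4.5]{LL}. For given $a,b,v$,
\begin{equation}\label{span}
{\rm span}\{a_mb_nv\}={\rm span}\{b_na_mv\}={\rm span}\{(a_mb)_nv\}.
\end{equation}

\begin{lem}\label{simple}
(i) The trace of an endomorphism of a finite rank $R\langle g\rangle$-lattice reduces modulo $p$ to its supertrace on the Tate cohomology.

(ii) If $a,b\in U$ are nonzero and homogeneous, then $b$ generates $U$ as a $U$-module, and $Y(a,z)b\neq0$.

(iii) If $\s\in C_\MM(g)$ has order prime to $p$, then each eigenspace of $\s$ on $U$ is an irreducible graded $U^\s$-module.
\end{lem}

\pf (i) The lattice is a sum of copies of $R$, $R\langle g\rangle$ and the augmentation ideal, and the claim is clear for each of these.

(ii) By nondegeneracy, $c_nb=\vac$ for some $c$ and $n$. The vectors killed by $Y(a,z)$ form a graded submodule by (\ref{span}), and it does not contain $\vac$.

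(iii) By (ii) and (\ref{span}), $U$ is spanned by the $c_nb$. Take $b$ in the eigenspace and compare eigenvalues. \eop

\begin{nota}\label{coord}\rm
Let $\G$ be the group of power series $\rho=z+a_1z^2+a_2z^3+\cdots$. In characteristic 0, the $L_n$ with $n>0$ exponentiate to an action $A$ of $\G$. The grading extends it to series whose leading coefficient is a unit. With $\rho_z(w)=\rho(z+w)-\rho(z)$, we have Huang's formula \cite[Chapter 6]{FB}
\begin{equation}\label{huang}
A(\rho)Y(a,z)A(\rho)^{-1}=Y(A(\rho_z)a,\rho(z)).
\end{equation}
The part of $A(\rho)$ which lowers weights by $n$ is homogeneous of degree $n$, where $\deg a_i=i$. Also $A(z/(1-az))=e^{aL_1}$.
\end{nota}

\begin{lem}
If $p$ is odd, $A(\rho)$ preserves $V\otimes R[a_1,a_2,\dots]$. So $\G$ acts on $U$, and (\ref{huang}) holds there.
\end{lem}

\pf The Leech lattice VA $V_\Lambda$ is generated by the primary vectors $e^\a$, so it is preserved, by (\ref{huang}). Hence so is $V^\s$ for $\s\in2B$, by (\ref{form}). Finally, $V$ is the sum of the $V^\s$ for the three involutions of a $2B$-pure four-group. \eop

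\section{Generators for $p\ge7$}\label{large}

\subsection{Trace functions at a 2-torsion point}

Put $t=q^{1/2}$. For $a,b\in V$ define
\[
Z(a)=\sum_i q^{i-1}\tr_{V_i}a(0),\qquad
F(a,b)=\sum_{i,j}t^{i+j-2}\,\tr_{V_i}\,a(j-i)b(i-j).
\]
The series $\sum_nu^n(\vac,a(n)b(-n)\vac)$ lies in $R[u,(1-u)^{-1}]$. Let $F^*(a,b)$ be its value at $u=-1$. We define $Z$, $F$, $F^*$ on $U$ in the same way, using supertraces. By (\ref{simple})(i) they are the reductions of the functions on $V$. For two odd classes, the reduction is taken at a $g$-invariant tensor in $V\otimes V$ which represents their cup product.

Let $\M_w$ be the space of modular forms of weight $w$ for $\Gamma^0(2)$ with $t$-expansion in $R[[t]]$. The forms
\[
\epsilon=2E_2(\tau)-E_2(\tau/2)=1+24t+\cdots,\qquad
\varphi=\frac{\eta(\tau)^{16}}{\eta(\tau/2)^8}=t+8t^2+\cdots
\]
have weights 2 and 4. The $\epsilon^{w/2-2j}\varphi^j$ with $0\le j\le w/4$ are an $R$-basis of $\M_w$. So a nonzero reduction of a form in $\M_w$ has order at most $w/4$ in $t$; this is Sturm's bound. Let $f^*$ be the constant term of $\tau^{-w}f(-1/\tau)$. Then $\epsilon^*=-2$ and $\varphi^*=1/16$.

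\begin{lem}\label{modular}
Let $p\ge5$. There is $\rho\in\G(R[[q]])$ with the following property. For $a,b\in V_h$, put $\tilde a=A(\rho)a$ and $\tilde b=A(\rho)b$. Then
\[
\Delta Z(\tilde a)\in\M_{h+12},\qquad \Delta F(\tilde a,\tilde b)\in\M_{2h+12},\qquad
(\Delta F(\tilde a,\tilde b))^*=F^*(\tilde a,\tilde b)|_{q=0}.
\]
\end{lem}

\pf Let $\wp(w)$ be the Weierstrass function of $2\pi i(\ZZ+\ZZ\tau)$, and put $\xi=-2\wp/\wp'$. Then $w=\mu(\xi)=\xi+\sum f_j\xi^{j+1}$, where $f_j$ is a modular form of level 1 and weight $j$. The $q$-expansion of $\wp$ shows that $\xi\in y+y^2\ZZ[\frac16][[q,y]]$, where $y=e^w-1$. Therefore $\rho=e^\mu-1$ lies in $\G(R[[q]])$.

The operator $A(e^w-1)$ maps $V_n$ onto Zhu's space $V_{[n]}$, over $\mathbb C$. So $\tilde a=A(e^w-1)A(\mu)a$ is a sum of terms $fv$, where $v\in V_{[n]}$ and $f$ is a form of level 1 and weight $h-n$. By (\ref{zhu}), $\Delta Z(\tilde a)$ is modular of weight $h+12$. Likewise, $\Delta$ times the two-point function of $\tilde a,\tilde b$ is a polynomial of weight $2h+12$ in $\wp,\wp',E_4,E_6$.

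The series $F$ is the two-point function at the 2-torsion point $u=t$, where $\wp'=0$ and $\wp=\epsilon/12$. The map $\tau\mapsto-1/\tau$ exchanges this point with $u=-1$. All coefficients lie in $R$, because they are traces on $V$. \eop

\subsection{The generation theorem}

\begin{thm}\label{gen}
Let $g$ be any element of prime order $p\ge7$. Let $h\ge3$, and let $S$ be the subVA generated by the $U_n$ with $n<h$. If $S_h\ne U_h$, then $h=3$ and $p=47$.
\end{thm}

\pf {\it Step 1.} By (\ref{huang}), $S$ is stable under $\G$, and so under the $L_1^{(j)}$. It is also stable under the $L_{-1}^{(j)}$. Hence $S^\perp$ is stable under the modes of $S$ and under the $L_{\pm1}^{(j)}$. Using skew-symmetry, we get
\begin{equation}\label{perp}
s(n)x,\ x(n)s\in S^\perp\quad(s\in S,\ x\in S^\perp),\qquad S^\perp_n=0\quad(n<h).
\end{equation}
Choose a nonzero $x\in S_h^\perp$, either even or odd. It is killed by the $L_1^{(j)}$, $j>0$, so $x_{2h-1}x'=\pm(x,x')\vac$ for $x'\in U_h$. Choose $x'$, of the same parity as $x$, with $x_{2h-1}x'=\vac$.

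{\it Step 2.} We claim that $A(\rho)x=x+\chi(\rho)\vac$ for a homomorphism $\chi$ from $\G$ to the additive group. Let $s\in S$ and $m>0$. By (\ref{huang}), $A(\rho)^{-1}s(m)A(\rho)$ is a combination of modes of $S$ which lower weights. These kill $x$ by (\ref{perp}). So each homogeneous component $y$ of $A(\rho)x$ is killed by all such $s(m)$. If $y$ has weight $n$ with $0<n<h$, invariance of the form gives $(y,U_n)=0$, so $y=0$. The claim follows.

The polynomial $\chi$ is homogeneous of degree $h$. Since $L_nx=0$ for $n>0$, its differential vanishes at the identity, hence everywhere. So $\chi$ is a polynomial in the $a_i^p$. It vanishes on the series $z/(1-az)$, so it does not involve $a_1^h$. Therefore
\begin{equation}\label{chi}
\chi=0\quad\text{if }h<2p.
\end{equation}
Also $\chi=0$ if $x$ is odd.

{\it Step 3.} Take $\rho$ as in (\ref{modular}). Then $\tilde x=x+\chi\vac$ with $\chi\in k[[q]]$, and $\tilde x'-x'\in S[[q]]$. We show that
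\begin{equation}\label{expand}
\Delta F(x,\tilde x')=2t^h(1+2ht+O(t^2)),\qquad F^*(x,\tilde x')=(-4)^{-h}.
\end{equation}
By (\ref{perp}), the $(i,j)$ term of $F(x,b)$ vanishes when $i,j<h$. Since $U_1=0$, the only terms with $i+j\le h+1$ that remain have $i=0$ or $j=0$. For $b\in S$, these vanish too, because $S_0^\perp=0$. For $b=x'$, the terms $(0,n)$ and $(n,0)$ both equal $\binom{n+h-1}{2h-1}$, by the translation formula and skew-symmetry. This gives the first formula. The second follows from $\sum_n\binom{n+h-1}{2h-1}u^n=u^h/(1-u)^{2h}$. In the same way, $\Delta Z(x)=O(t^{2h})$.

{\it Step 4.} Suppose that $x$ is even. Since $F(\vac,b)=Z(b)$, the terms involving $\chi$ cancel in
\[
\Delta^2\big(F(\tilde x,\tilde x')Z(\vac)-Z(\tilde x)Z(\tilde x')\big)
=\Delta^2\big(F(x,\tilde x')Z(\vac)-Z(x)Z(\tilde x')\big).
\]
The left side is the reduction of a form in $\M_{2h+24}$. The right side is $2t^h+\cdots$. Hence $h\le(2h+24)/4$, that is, $h\le12<2p$. By (\ref{chi}), $\chi=0$.

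{\it Step 5.} So $\tilde x=x$ for either parity, and $f=\frac12\Delta F(x,\tilde x')$ is the reduction of a form in $\M_{2h+12}$. By (\ref{expand}),
\[
f=t^h(1+2ht+\cdots),\qquad f^*=\tfrac12(-4)^{-h}.
\]
Sturm's bound gives $h\le6$. In each case, the first one or two coefficients determine $f$, and one condition is left over.
\[
\begin{array}{|c|c|c|c|}\hline
h&f&\text{remaining condition}&p\text{ divides}\\ \hline
6&\varphi^6&48=12&36\\
5&\epsilon\varphi^5&64=10&54\\
4&\varphi^4(\epsilon^2-72\varphi)&-2^{-17}=2^{-9}&257\\
3&\varphi^3(\epsilon^3-90\epsilon\varphi)&13\cdot2^{-14}=-2^{-7}&141\\ \hline
\end{array}
\]
The first two conditions compare coefficients of $t^{h+1}$, and the last two compare values of $f^*$. Since $p\ge7$ and $257$ does not divide $|\MM|$, we have $h=3$ and $p=47$. \eop

\begin{coro}\label{vir}
Theorem \ref{structure}(i) holds for $p\ge7$. For $p=59$ and $71$, $U\cong Vir(24)$.
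\end{coro}

\pf For $p=47,59,71$ we have $U_2=k\w$, and $U$ is simple by (\ref{simple}). For $p=47$ we have $\dim U_3=2$, whereas $\w$ generates only $kL_{-1}\w$ in weight 3. \eop

\section{The covering procedure for $2A$, $3A$ and $5A$}\label{cover}

\begin{nota}\rm
Let $g$ be in $2A$, $3A$ or $5A$. As in \cite[Sections 4, 5]{BR}, we may assume that $g$ centralizes the element $\s$ of (\ref{form}), and that $L=\Lambda^g$ is respectively $BW_{16}$, $K_{12}$ or the icosian lattice $Q_8(1)$. Then $\Lambda\otimes\ZZ_p$ is a permutation module for $g$. The lattice $L$ is $p$-modular and is generated by its minimal vectors, which have norm 4 \cite{CS}.

Put $W=\hat H^*(g,V_\Lambda)$. It is graded by $L$, and $U^\s=W^\s$. The space $\h=W_1=(L/pL^*)\otimes k$ is nondegenerate. Let $\zeta\in k$ have order $\ell$, and let $\h^\pm$ be the $\zeta^{\pm1}$-eigenspaces of $\s$. If $\ell=2$, both equal $\h$. Their dimension $r$ is $4$, $6$, $4$ respectively. A minimal vector $\a$ is not in $pL^*$, so it pairs nontrivially with $\h^+$ and with $\h^-$.

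Put $\pi=\sum_{i<\ell}\s^i$ and $E^\a=\pi e^\a$. Define $s_{\a,n}$ by $\sum s_{\a,n}z^n=\exp(\sum_{n>0}\a(-n)z^n/n)$.
\end{nota}

The next lemma is the covering argument of \cite[Section 5]{GL}. See \cite{GL2} for the simple quotient of $V_L$ in this situation.

\begin{lem}\label{covering}
$W$ is generated by the $e^\a$, for $\a$ a minimal vector of $L$.
\end{lem}

\pf The element $g$ acts on the $e^\a$, $\a\in L$, by a $\s$-invariant character of $p$-power order. This character is trivial, since $(1-\s)L$ has index prime to $p$.

Let $b$ run over a permutation basis of $\Lambda\otimes\ZZ_p$. The products of monomials in the $s_{b,n}$ with suitably normalized $e^\a$ are a permutation basis of $V_\Lambda$. So $W$ has a basis consisting of the fixed products. If $b$ is not fixed and $c=\sum_jg^jb$, then $\prod_js_{g^jb,n}\equiv s_{c,pn}$ modulo norms. Hence $V_L$ maps onto $W$. The VA $V_L$ is generated by the stated vectors \cite{DG}. \eop

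\begin{prop}\label{gensmall}
$U$ is generated by $U_2$.
\end{prop}

\pf The dimension of $W_2^\s$ is $1456$, $399$, $70$ respectively, which is less than $\dim U_2$. As eigenspaces for inverse eigenvalues are dual, every eigenspace of $\s$ meets $U_2$. By (\ref{simple})(iii), it suffices to show that the subVA $S$ generated by $W_2^\s$ is $W^\s$. Below, $\a$ is a minimal vector, $x\in\h^+$ and $y\in\h^-$.

{\it Step 1.} Choose $x,y$ spanning a totally isotropic space, with $(x,\a)(y,\a)\ne0$. The operator $(x(-1)y(-1)\vac)_1$ preserves $S$, and its semisimple part is $x(0)y(0)$. This part is zero in lattice degree $0$. It is nonzero in the degrees $\s^i\a-\s^j\a$ with $i\neq j$. So if a vector of $S$ involves only these degrees, its component of degree $0$ lies in $S$.

The component of degree $0$ in $Y(E^\a,z)E^{-\a}$ is, up to sign,
\[
Q(z)=z^{-4}\sum_n\pi(s_{\a,n})z^n.
\]
Thus $\pi(s_{\a,n})\in S$ for all $n$.

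{\it Step 2.} Now let $x,y$ be orthogonal to $\a$. If $y'\in\h^-$ and $(y',\a)=1$, then $(x(-1)y'(-1)\vac)_0E^\a=\pi(x(-1)e^\a)$. So this vector lies in $S$, and likewise $\pi(y(-1)e^{-\a})\in S$. The component of degree $0$ in their product is $\pm Y(x,z)y(-1)Q(z)$. By Step 1,
\[
\sum_{j=0}^{m-1}\pi(s_{\a,j})_{-1}\,x(j-m)y(-1)\vac\in S\qquad(m\ge1).
\]
Since $\pi(s_{\a,0})=\ell\vac$, induction on $m$ gives $x(-m)y(-1)\vac\in S$.

There are minimal vectors $\a_1,\dots,\a_r$ which are a basis of the dual of $\h^+$, and also of $\h^-$. Take the dual bases of $\h^+$ and $\h^-$. As $r\ge3$, each pair of basis vectors is orthogonal to some $\a_i$. So the conclusion holds for all $x$ and $y$. By (\ref{span}), every operator $x(m)y(n)$ preserves $S$. Hence so does every monomial with equally many modes from $\h^+$ and $\h^-$.

{\it Step 3.} Let $\ell=3$, and choose $y$ with $(y,\a)=1$. Then $y(1)^3\pi(s_{\a,3})=3\vac$. By Step 2, $x_1(m_1)x_2(m_2)x_3(m_3)\vac\in S$ for all $x_i\in\h^+$. By (\ref{span}), these cubic operators preserve $S$. The same holds for $\h^-$.

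{\it Step 4.} So, for either value of $\ell$, every $\s$-invariant monomial in the modes of $\h$ preserves $S$. If $(x,\a)=1$, then $e^\a$ is a combination of the $x(0)^iE^\a$. By (\ref{covering}), $W$ is generated by $\h$ and $S$. By (\ref{span}), $W$ is spanned by monomials in the modes of $\h$ applied to $S$. Taking fixed points gives $W^\s=S$. \eop

This completes the proof of Theorem \ref{structure}(i).

\section{The classes $3B$, $5B$, $7B$, $13B$ and symplectic groups}

\begin{nota}\label{fermions}\rm
Let $p$ be odd, and let $\h$ be a symplectic space over $k$ of dimension $d$. Consider odd operators $x(n)$, $x\in\h$, with
\begin{equation}\label{cliff}
x(m)y(n)+y(n)x(m)=m\langle x,y\rangle\delta_{m+n,0}.
\end{equation}
For $n\in\ZZ$, let $\F$ be the irreducible graded module generated by a vector of weight $0$ which is killed by the $x(n)$, $n\ge0$. For $n\in\frac12+\ZZ$, define $\F_{tw}$ in the same way, from a vector of weight $3/2$. Each is an exterior algebra on the $x(-n)$ with $n>0$ and $n\ne0$ in $k$.

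Then $\F$ is a VA, $\F_{tw}$ is a twisted module, and $Sp(\h)$ acts compatibly on both. The superscripts $+$ and $-$ denote the parts of even and odd exterior degree. In characteristic 0, the automorphisms of $\F^+$ were studied by Abe \cite{Abe}.
\end{nota}

\begin{thm}\label{symp}
Let $g\in pB$ with $p\in\{3,5,7,13\}$, and put $d=24/(p-1)$. The even part $U^0$ of $U$ is $\F^+$, the odd part $U^1$ is the module $\F_{tw}^-$, and $\Aut(U)=Sp_d(k)$.
\end{thm}

\pf We may assume that $g$ centralizes $\s$ and has no nonzero fixed points on $\Lambda$. By (\ref{cohom}), $\s$ is the parity operator of $U$.

{\it The even part.} The weight 1 space of $\hat H^*(g,V_\Lambda)$ is $\h=\hat H^1(g,\Lambda\otimes R)$. It is symplectic of dimension $d$, and its modes satisfy (\ref{cliff}). So the subVA which it generates maps onto $\F$. The graded dimension of $U^0=\hat H^*(g,V_\Lambda)^\s$ is the trace of $g$ on $V_\Lambda^\s$, namely
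\[
\tfrac12\Big(\prod_{p\nmid n}(1-q^n)^d+\prod_{p\nmid n}(1+q^n)^d\Big).
\]
This is the graded dimension of $\F^+$. Hence $U^0\cong\F^+$.

{\it The odd part.} The $(-1)$-eigenspace $V^-$ of $\s$ lies in the twisted module of the complex Leech lattice VOA \cite{FLM}. That module carries operators $\a(n)$, for $\a\in\Lambda$ and $n\in\frac12+\ZZ$. By twisted associativity, $\a(m)\beta(n)v$ is a $\ZZ[\frac12]$-combination of vectors $(\a_i\beta)_jv$. So $\a(m)\beta(n)$ preserves $V^-$, and the lattice $N=V^-+\sum\a(n)V^-$ is stable under all $\a(n)$. Therefore $\hat H^*(g,N)$ is a module for (\ref{cliff}). Its part of integral weight is $U^1$.

The map $\Lambda\otimes N_{3/2}\to V_2^-$, $\a\otimes v\mapsto\a(-\frac12)v$, is bijective. Indeed, $\sum\a_i(-\frac12)\a_i^*(\frac12)=\frac12$ on $V_2^-$, for dual bases of $\Lambda$. Since $T_g=q^{-1}+(\binom d2-d)q+\cdots$, we have $U_2^1\neq0$. By the K\"unneth formula, $\hat H^*(g,N_{3/2})$ contains some $v\ne0$. The module generated by $v$ maps onto $\F_{tw}$. Since $U^1$ is irreducible (\ref{simple}), we get $U^1\cong\F_{tw}^-$.

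{\it The action of $Sp(\h)$.} The group now acts on $U$, and respects the products $U^0\times U\to U$. Let $\gamma\in Sp(\h)$. By translation covariance, $\gamma e^{zL_{-1}}\gamma^{-1}e^{-zL_{-1}}$ commutes with the modes of $U^0$. Its nonconstant coefficients are endomorphisms of positive degree of the irreducible modules $U^0$ and $U^1$, so they vanish. Thus $\gamma$ commutes with the $L_{-1}^{(j)}$. By skew-symmetry it respects $U^1\times U^0\to U^1$.

On each $U^i$, the adjoint of $x(m)y(n)$ is $\pm y(-n)x(-m)$, and this determines the bilinear form up to a scalar. As $Sp(\h)$ is perfect, it preserves the form. So it commutes with the $L_1^{(j)}$. Invariance of the form now shows that it respects $U^1\times U^1\to U^0$. It fixes $\w$, since $\w/2$ is the identity of the algebra $U_2$. So $Sp(\h)\le\Aut(U)$.

{\it Generators.} We claim that $U_2$ generates $U$. For $p\ge7$ this is (\ref{gen}). Let $p\le5$. It suffices to show that $\F_2^+$ generates $\F^+$. Write $\h$ as an orthogonal sum of at least two planes $\h_i$, with Virasoro elements $\w^i$. Take $x\in\h_i$ and $y\in\h_j$ with $i\ne j$. The modes of $x(-1)y(-1)\vac$ are the sums $\sum_nx(n)y(m-n)$. Applying polynomials in ${\rm ad}\,\w^i(0)$, we isolate the terms with $n$ in a given class modulo $p$.

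The series $\sum_nx(a+pn)z^{-n-1}$, for $0<a<p$, are 24 free fermions with Fock space $\F$. By the boson--fermion correspondence over $\ZZ$, they identify $\F^+$ with $V_{D_{12}}$. The operators just isolated are the modes of the root vectors which join different planes $\h_i$. These roots generate the lattice $D_{12}$, so the modes generate $\F^+$ from $\vac$. This proves the claim.

{\it Conclusion.} An automorphism preserves the symplectic form $u_3u'$ on $U_2^1\cong\h$. After multiplying it by an element of $Sp(\h)$, we may assume that it is trivial on $U_2^1$. The vector $x(-1)y(-1)\vac$ acts on $U^1_2$ as $x(-\frac12)y(\frac12)-y(-\frac12)x(\frac12)$ plus a scalar. So only multiples of $\w$ in $U_2^0$ act as scalars, and $\w$ acts as 2. Thus $U_2^0$ acts faithfully on $U_2^1$. The automorphism is therefore trivial on $U_2$, and so on $U$. \eop

\section{The class $2B$ and the lattice $D_{12}^+$}

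The complex superalgebra $V_{D_{12}^+}$ underlies Duncan's moonshine module for Conway's group \cite{Du}. The following theorem is the analogue for $2B$ of the theorem of \cite{GL}. Steps 2--4 of its proof replace the usual recognition of lattice VOAs by Heisenberg operators, as in \cite{LX}.

\begin{thm}\label{2B}
For $g\in2B$, $U\cong(V_{D_{12}^+})^{[2]}$ and $\Aut(U)=HSpin_{24}(k)$.
\end{thm}

\pf We may assume that $g$ centralizes $\s$, of order 3, and acts as $-1$ on $\Lambda$. Let $U^0,U^1,U^2$ be the eigenspaces of $\s$, where $U^0=U^\s$.

{\it Step 1.} For $\a\in\Lambda$ we have $(1-g)s_{\a,2}=\a(-2)\vac$ and $(1+g)s_{\a,2}=\a(-1)^2\vac$. So both vectors vanish in $\hat H^*(g,V_\Lambda)$, and so do their vertex operators. Hence $\a(n)=0$ for even $n$, and $\a(n)^2=0$ for odd $n$. The remaining modes are those of 24 free fermions in the variable $z^2$.

Choose a symplectic basis of $\Lambda\otimes k$ made of eigenvectors of $\s$. Then the weight 1 space generates $(V_{\ZZ^{12}})^{[2]}$, and the fixed points of $\s$ in it are
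\[
(V_K)^{[2]},\qquad K=\{x\in\ZZ^{12}\mid\textstyle\sum x_i\equiv0\bmod3\}.
\]
Their graded dimension is $\frac13\sum_j\prod_{n\text{ odd}}\det(1+\s^jq^n)$. Replacing $q$ by $-q$ gives the trace of $g$ on $V_\Lambda^\s$. So (\ref{cohom}) gives $U^0=(V_K)^{[2]}$.

Now $\dim U_2=276$ and $\dim U_2^0=144$. Hence $U^1$ and $U^2$ have lowest weight 2, with multiplicity 66. For $\a\in K$, the vector $e^\a$ has weight $\a^2=(\a,\a)$. It is killed by $L_{-1}$, so $Y(e^\a,z)$ is a series in $z^2$.

{\it Step 2.} For nonzero homogeneous $a,b\in U$, let $\ord(a,b)$ be the order of $Y(a,z)b$, and let $a\circ b$ be its leading coefficient. These exist by (\ref{simple}), and are symmetric in $a,b$. The weight of $a\circ b$ is $\wt\,a+\wt\,b+\ord(a,b)$. The Borcherds identity gives
\begin{equation}\label{prod}
Y(a^1,z_1)\cdots Y(a^r,z_r)b=\prod_{i<j}(z_i-z_j)^{\ord(a^i,a^j)}\prod_iz_i^{\ord(a^i,b)}\cdot f,
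\end{equation}
where $f\in U[[z_1,\dots,z_r]]$. In particular, $\ord(c,a\circ b)\ge\ord(c,a)+\ord(c,b)$. When these orders add exactly, $f(0)=a^1\circ\cdots\circ a^r\circ b$, with any bracketing.

Put $n_\a(v)=\ord(e^\a,v)$ for $\a\in K$. This is an even integer, and $n_{\a+\beta}\ge n_\a+n_\beta$. Say that $v$ has {\it type} $\l\in K^*$ if $n_\a(v)=2(\a,\l)$ for all $\a$. Since $n_\a+n_{-\a}\le0$, it is enough to have the inequality $\ge$ for $\pm\a$ in a basis of $K$. So types add under $\circ$.

Each $U^j$ contains a vector with a type. To see this, take a basis $\a_i$ of $K$, and choose $v\in U^j$ which maximizes $\sum_i(n_{\a_i}+n_{-\a_i})$. Subject to this, choose $\wt\,v$ least. Replacing $v$ by $e^\beta\circ v$ increases $n_\a$ by at least $2(\a,\beta)$. By maximality, the increase is exact for $\a=\pm\a_i$. So $e^{-\a_i}\circ(e^{\a_i}\circ v)$ is also maximizing, and it has weight $\wt\,v+n_{\a_i}(v)+n_{-\a_i}(v)$. Hence $n_{\a_i}(v)+n_{-\a_i}(v)=0$ for all $i$, and $v$ has a type.

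{\it Step 3.} Let $v\in U^j$ have type $\l$. It generates $U^j$ over $U^0$, by (\ref{simple}). Apply (\ref{prod}) with $a^i=e^{\beta_i}$ and $b=v$, and put $\beta=\sum\beta_i$. A coefficient of $f$ of degree $m$ has weight $\wt\,v-\l^2+(\l+\beta)^2+m$. So the lowest weight space of $U^j$ is spanned by the nonzero vectors $e^\beta\circ v$ for which $\l+\beta$ is a shortest vector of $\l+K$.

For $j=0$, it follows that $\l\in K$ and $\wt\,v=\l^2$. Now let $j\ne0$. Among the nine cosets of $K$ in $K^*$, seven have 1 or 12 shortest vectors. The other two are $\pm\l_0+K$, where $\l_0=((-\frac23)^2,(\frac13)^{10})$. Each has 66 shortest vectors, of norm 2. By Step 1, $\l\in\pm\l_0+K$, and again $\wt\,v=\l^2$.

The types in $U^1$ and $U^2$ lie in opposite cosets, since $U^1\circ U^2\subset U^0$. So the set of all types is $L=K+\ZZ\l_0$. This lattice is unimodular of rank 12 and has no vectors of norm 1. Thus $L\cong D_{12}^+$.

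{\it Step 4.} By the weight formula, vectors of types $\l$ and $\mu$ have order $2(\l,\mu)$. If there were two independent vectors of type $\l$ in $U^j$, a combination of them would have type $\l$ and too large an order against a vector of type $-\l$. So there is one vector $v_\l$ of each type, up to scalars. The product $\circ$ on these is commutative and associative, so we may normalize to get $v_\l\circ v_\mu=v_{\l+\mu}$.

By (\ref{prod}) and a count of weights, the coefficient of $\vac$ in the series $Y(v_{\l_1},z_1)\cdots Y(v_{\l_r},z_r)\vac$ is $\prod_{i<j}(z_i-z_j)^{2(\l_i,\l_j)}$ if $\sum\l_i=0$, and is zero otherwise. The same holds for the $e^\l$ in $(V_L)^{[2]}$. Both VAs are generated by these vectors. Both have nondegenerate invariant forms, so a vector is zero exactly when no product of modes takes it to $\vac$. Hence $v_\l\mapsto e^\l$ is an isomorphism.

{\it Step 5.} The space $U_3$ has basis the $2048$ vectors $e^\l$ with $\l^2=3$, and it generates $U$. So the group $G$ of graded automorphisms is a closed subgroup of $GL(U_3)$. It contains the torus $\mathbb T={\rm Hom}(L,k^\times)$. It also contains the root groups $\exp(c\,e^\a_0)$ of $V_L$, which are integral because $(e^\a_0)^2$ kills these generators. Together they generate $G_0=HSpin_{24}(k)$, which is irreducible on $U_3$. So $G$ is reductive.

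An element centralizing $\mathbb T$ multiplies the $e^\l$ by a character of $L$, so it lies in $\mathbb T$. An element normalizing $\mathbb T$ preserves $\ord$, so it induces an element of $O(L)=W(D_{12})$. Thus $G$ and $G_0$ have the same maximal torus, with the same normalizer. It follows that $G$ is connected and has the same number of roots as $G_0$. So $G=G_0$.

Finally, the map $a\mapsto a_1$ from $U_2$ to ${\rm End}(U_3)$ is injective, and $\w_1$ is a scalar on $U_3$. So $G$ fixes $\w$. \eop

\section{Automorphism groups for elements of type $p+$}

\begin{nota}\rm
Let $g$ have type $p+$. Put $G=\Aut(U)$ and $H=C_\MM(g)/\langle g\rangle$. The space $U_2$ is a commutative algebra under $ab=a_1b$. It has the associative form $(a,b)\vac=a_3b$, and $\w a=2a$, $(\w,\w)=12$.

For $p\ge5$, let $P=\w^\perp\subset U_2$, and let $a*b$ be the projection of $ab$ to $P$. For $p\le3$, let $P=\w^\perp/k\w$. If $p=2$, the product of $U_2$ induces a product $*$ on $P$. Put $D=\dim P$ and $M_a=a*(\cdot)$.
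\end{nota}

By (\ref{cohom}), $H$ acts faithfully on $U$, because $T_{gc}\ne T_g$ for $p$-regular $c\ne1$ and $O_p(H)=1$. For $p\ne47$, Theorem \ref{structure}(i) makes $G$ a closed subgroup of $GL(U_2)$; see \cite[Section 1]{CK}. For $p\le19$, the group $H$ is simple and $P$ is irreducible (\ref{groups}). For $p\ge5$, reduction of (\ref{norton}) gives the following traces on $P$:
\begin{equation}\label{traces}
\tr M_a=0,\qquad \tr M_aM_b=\tfrac{2\cdot13^2\cdot41}{3}(a,b),\qquad \tr M_aM_bM_c=899\,(a*b,c).
\end{equation}

\subsection{The action on $P$}

\begin{lem}\label{onP}
Let $p\le31$. Then $G$ is faithful on $P$, and $*$ is nonzero if $p\ne3$. If $p\le19$, then $G$ contains no scalar on $P$ other than 1, and no classical group with natural module $P$.
\end{lem}

\pf A classical group in dimension at least 5 preserves no nonzero product on its natural module, and neither does a scalar other than 1. So for $p\neq3$ only the first two claims need proof.

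{\it Let $p\ge5$.} Faithfulness is clear. If $p\ne13$, then $*\neq0$ by (\ref{traces}). If $p=13$, then $g$ centralizes a $2A$ involution. So it fixes the corresponding Ising vector $e\in V_2$ \cite{Mi}. The vector $v=e-\w/48$ satisfies $v*v=\frac{23}{12}v$ and $(v,v)=\frac{47}{192}$. Hence $*\ne0$.

{\it Let $p=2$.} We use the notation of Section \ref{cover}. Put $a=x(-1)y(-1)\vac$. Then $(a,\w)=(x,y)$ and $aE^\a=(x,\a)(y,\a)E^\a$. So $*\neq0$, and $P*P=P$ by irreducibility.

Let $\phi\in G$ be trivial on $P$. Since $\w U_2=0$, $\phi$ fixes all products of elements of $\w^\perp$, and so it fixes $\w^\perp$. Being an isometry, it has the form $b\mapsto b+\mu(b,\w)\w$. Choose $x,y$ orthogonal to $\a$ with $(x,y)=1$. Then $a_0E^\a=0$, and applying $\phi$ gives $\mu L_{-1}E^\a=0$. But $L_{-1}E^\a=\pi(\a(-1)e^\a)\ne0$. So $\mu=0$.

{\it Let $p=3$.} Let $\phi$ be trivial on $P$, and write $\phi a=a+\l(a)\w$ for $a\in\w^\perp$. Invariance of $(ab,c)$ gives
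\[
\l(a)(b,c)+\l(b)(a,c)+\l(c)(a,b)=0,
\]
whence $\l=0$. In odd characteristic, an isometry which fixes $\w^\perp$ pointwise is trivial, since $\w$ is isotropic. So $G$ is faithful on $P$.

The group $G$ is orthogonal on $P$. Suppose that it contains $-1$ or a classical group. Then it contains $Y=\langle-1\rangle\times H$ or the monomial group $Y=2^{780}{:}A_{781}$. In both cases $Y$ is irreducible on $P$, and $E=O_2(Y)$ has no nonzero fixed vector in $P$ or in $P^{\otimes3}$. So $U_2=P'\perp C$, where $P'\cong P$ and $C=U_2^E$, and $P'P'\subset C$. The plane $C$ contains $\w$, so $Y$ acts trivially on it. By Schur's lemma, $C$ acts on $P'$ by scalars.

It follows that $vw=0$ for orthogonal $v,w\in P'$. So every element of $U_2$ acts as a scalar on a subspace of codimension at most 3. But for a minimal vector $\beta$ of $K_{12}$, the element $\beta(-1)^2\vac$ has eigenvalue $(\a,\beta)^2$ on $E^\a$. Each of the values 0 and 1 occurs more than three times. This is a contradiction. \eop

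\subsection{The primes $p\le19$}

\begin{prop}\label{smallaut}
If $p\le19$, then $G\cong\Aut(H)$.
\end{prop}

\pf The normalizer of $\langle g\rangle$ in $\MM$ induces all of $\Aut(H)$ on $H$ (\ref{groups}). By (\ref{onP}), $C_G(H)=1$. So it suffices to show that $H$ is normal in $G$. We begin with the standard reduction to an almost simple group.

The group $G$ is primitive on $P$. If $H\ne A_5$, this holds because $H$ has no proper subgroup of index dividing $D$. If $H=A_5$, a block would be one of the two lines stabilized by a subgroup $A_4$, but an element of $G$ normalizing this $A_4$ exchanges these lines.

So abelian normal subgroups of $G$ are scalar, hence trivial. Let $X$ be the identity component of $G$ if $G$ is infinite, and a minimal normal subgroup otherwise. Then $X$ is a product of nonabelian simple groups, and $P$ is a homogeneous $X$-module. There are at most $\log_2D$ factors, so $H$ normalizes each of them. The $H$-module $P$ is not a tensor product of smaller projective representations, since $D$ is prime or $D<m^2$, with $m$ as in (\ref{groups}).

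Hence $X$ is simple and irreducible on $P$. So $G\le\Aut(X)$, and $H\le X$ by Schreier's conjecture. Suppose that $X\ne H$.

{\it Case 1: $X$ is algebraic, or of Lie type in characteristic $p$.} By Steinberg's tensor product theorem, $P$ is a twist of a restricted module. The least degree $n$ of a nontrivial projective representation of $X$ over $k$ satisfies $m\le n\le D$. By \cite{Lu}, one of the following holds.
\begin{itemize}
\item $X$ is classical with natural module $P$.
\item $D=16$ and $P$ is a half-spin module for type $D_5$.
\item $D=6$ and $P$ is a symmetric square for type $A_2$.
\item $D=5$ and $X$ has type $A_1$.
\end{itemize}
The first is excluded by (\ref{onP}). In the next two, $P$ is not self-dual. In the last, $G$ embeds in $PGL_2(k)$, where $A_5$ is self-normalizing. This contradicts the existence of an element inducing an outer automorphism of $H$.

{\it Case 2: $X$ is any other finite simple group, and $p\le7$.} If $X=A_n$, then $n-2\le D$, whereas $H$ has no faithful permutation representation of such a degree. If $X$ is sporadic, it has no representation of degree $D$, by (\ref{groups}). Let $X$ be of Lie type in another characteristic. Since $H$ has no faithful projective representation of degree less than 50, $X$ has type $E_7$ or $E_8$, or is classical of dimension at least 50. Then $D>4370$ by \cite{LS}, which is false.

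{\it Case 3: $X$ is any other finite simple group, and $11\le p\le19$.} The candidates are listed in (\ref{groups}). The subgroup $M_{12}$ of $A_{17}$ is reducible on $P$. In $S_{13}$ and $S_7$, no element induces an outer automorphism of $L_3(3)$ or $L_2(7)$. The representations of $U_3(3)$, $L_2(11)$ and $U_4(2)$ in question are not orthogonal.

There remains $X=A_6$, with $p=19$. Then $P$ is a deleted permutation module, and $*$ is a multiple of the projected coordinatewise product. For this product, the ratio of the cubic to the quadratic constant in (\ref{traces}) is $(1-\frac36)/(1-\frac26)=\frac34$, which is $15$ in $k$. But (\ref{traces}) gives $2697/13858$, which is $8$ in $k$. This contradiction completes the proof. \eop

\subsection{The primes $p\ge23$}

\begin{prop}\label{largeaut}
For $p=23,29,31,41,47,59,71$, the group $G$ is respectively $S_4,S_3,S_3,2,2,1,1$. For $p=41$, $U\cong Vir(12)\otimes Vir(12)$.
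\end{prop}

\pf For $p=23$, $H=S_4$ is faithful on $P$ and $D=3$. In an orthonormal eigenbasis for $O_2(H)$, the nonzero cubic form $(a*a,a)$ is a multiple of $x_1x_2x_3$. Its stabilizer in $O(P)$ has order 24.

For $p=29$ and $31$, $D=2$ and $H$ has an element of order 3. Its eigenvectors $x,y$ are isotropic, and $x*x=\a y$, $y*y=\beta x$, $x*y=0$. By (\ref{traces}), $\a\beta=\tr M_xM_y\ne0$. So the stabilizer of $*$ in $O(P)$ is $S_3$. The normalizer of $\langle g\rangle$ induces all of it (\ref{groups}).

For $p=41$, write $P=kv$ with $(v,v)=3$. By (\ref{traces}), $v*v=0$, so $vv=\w/2$. Hence $\w/2\pm v$ are commuting Virasoro elements of central charge 12. They generate the simple VA $U$, so $U\cong Vir(12)\otimes Vir(12)$. The exchange of the factors sends $v$ to $-v$, and $O(P)=\{\pm1\}$.

For $p=47$, $U$ is generated by $\w$ and the line in $U_3$ killed by $L_1$. This line is nonsingular, so $G$ acts on it by $\pm1$. Also $|H|=2$.

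For $p=59$ and $71$, use (\ref{vir}). \eop

\noindent{\bf Proof of Theorems \ref{main} and \ref{structure}.} Theorem \ref{structure} is contained in (\ref{vir}), (\ref{gensmall}), (\ref{symp}), (\ref{2B}) and (\ref{largeaut}). Theorem \ref{main} follows from (\ref{symp}), (\ref{2B}), (\ref{smallaut}) and (\ref{largeaut}), except for $3C$. For that class, $U\cong(V_{E_8})^{[3]}$ by \cite{GL}, and its automorphism group is $E_8(k)$ \cite{GL,CK}. \eop

\appendix
\section{Results quoted from the literature}

\begin{thm}[\cite{C}; also \cite{BR} for odd $p$]\label{form}
The Moonshine VOA has an $\MM$-invariant self-dual form $V$ over $R$ which contains $\w$ and has the following property. Let $\ell=2$ if $p$ is odd and $\ell=3$ if $p=2$, and let $\s\in\ell B$. Then $V^\s\cong V_\Lambda^\s$. Here $V_\Lambda$ is the standard form of the Leech lattice VOA over $R$, and on it $\s$ denotes a lift of a fixed point free isometry of order $\ell$. Under this isomorphism, $C_\MM(\s)$ acts by restrictions of automorphisms of $V_\Lambda$ which commute with $\s$.
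\end{thm}

For odd $p$, this property determines $V$, since $V$ is a sum of conjugates of $V^\s$. So the form used in \cite{GL} gives the same $V$.

\begin{thm}[\cite{BR,B98,B99,C}]\label{cohom}
For $p$-regular $c\in C_\MM(g)$, the graded Brauer supertrace of $c$ on ${}^gV$ is the McKay--Thompson series $T_{gc}$. If $g$ has type $p+$, then $\hat H^1(g,V)=0$. If $g\in2B$, then $\hat H^0$ vanishes in odd weights and $\hat H^1$ in even weights. If $g\in3B,5B,7B,13B$ and $\s$ is as in the proof of (\ref{symp}), then $\s$ acts as $(-1)^i$ on $\hat H^i$.
\end{thm}

\begin{thm}[\cite{Z}; see also \cite{DM}]\label{zhu}
Let $a\in V_{[m]}$ and $b\in V_{[n]}$, over $\mathbb C$. Then $\Delta Z(a)$ is a modular form of level 1 and weight $m+12$. For $|q|<|u|<1$ and $u=e^w$, the function
\[
\Delta\sum_ju^j\,\tr\,a(j)b(-j)q^{L_0-1}
\]
is a polynomial in $\wp(w),\wp'(w),E_4,E_6$, homogeneous of weight $m+n+12$.
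\end{thm}

The second statement follows from the first by Zhu's recursion formula.

\begin{thm}[Norton; see \cite{Ma}]\label{norton}
For $a,b,c\in V_2$ orthogonal to $\w$, the traces on $V_2$ satisfy
\[
\tr\,a_1=0,\qquad \tr\,a_1b_1=4620\,(a,b),\qquad \tr\,a_1b_1c_1=900\,(a_1b,c).
\]
\end{thm}

The line $R\w$ contributes $\frac23(a,b)$ and $(a_1b,c)$ to the last two traces. Subtracting these terms gives (\ref{traces}).

\begin{prop}\label{groups}
Let $g$ have type $p+$.

(i) {\rm\cite{ATLAS,W}} For $p=23,29,31,41,47,59,71$, the group $H$ is respectively $S_4,3,S_3,1,2,1,1$. For $p\le19$ it is given below. For $p\le31$, the normalizer of $\langle g\rangle$ induces $\Aut(H)$ on $H$.

(ii) {\rm\cite{ATLAS,JLPW,J}} For $p\le19$, the Brauer character given by (\ref{cohom}) shows that $P$ is irreducible. Its degree $D$, and the least degree $m$ of a faithful projective representation of $H$ over $k$, are as follows.
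\[
\begin{array}{|c|c|c|c|c|c|c|c|c|}\hline
p&2&3&5&7&11&13&17&19\\ \hline
H&\mathbb B&Fi_{24}'&HN&He&M_{12}&L_3(3)&L_2(7)&A_5\\ \hline
D&4370&781&133&50&16&11&6&5\\ \hline
m&4370&781&133&50&10&11&3&2\\ \hline
\end{array}
\]

(iii) {\rm\cite{ATLAS,J}} Let $p\le7$. Then $H$ has no faithful projective representation of degree less than 50 over any field, and no proper subgroup of index at most $D+2$. A sporadic group which properly contains $H$ has no faithful representation of degree at most $D$.

(iv) {\rm\cite{HM}} Let $11\le p\le19$. Let $X$ be a finite simple group which properly contains $H$, is not of Lie type in characteristic $p$, and has an irreducible representation of degree $D$ over $k$. Then $X$ is $A_{17}$ for $p=11$; $A_{13}$ for $p=13$; $A_7$ or $U_3(3)$ for $p=17$; and $A_6$, $L_2(11)$ or $U_4(2)$ for $p=19$.
\end{prop}

\end{document}
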